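\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\rb}{\bar\rho}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
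\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Log}{Log}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sh}{\mathord}{mcy}{"58}

\title[Heegner cycles at the prime 2]{Heegner Cycles at the Prime 2 and the Beilinson--Bloch Conjecture in Quadratic Twist Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $f$ be a newform of even weight at least $4$ and odd level whose mod $2$ Galois representation has image $GL_2(\F_2)$. We prove that the $2$-part of the Birch and Swinnerton-Dyer formula for one elliptic curve congruent to $f$, over a suitable imaginary quadratic field, implies a rank one converse theorem for $f$: if the $2$-adic Selmer group of $f$ over that field has dimension at most one, then it is spanned by the Abel--Jacobi image of a Heegner cycle. We assume neither ordinarity nor the injectivity of any Abel--Jacobi or localization map.

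Combined with Smith's theorem on Selmer ranks and the recently announced $2$-part of the Birch and Swinnerton-Dyer formula, this shows that when $f$ has rational coefficients, the non-trivial cycle predicted by Beilinson and Bloch exists for $100\%$ of the twists of $f$ by odd discriminants with root number $-1$. For explicit newforms of arbitrarily large weight and discriminants prime to $14$, we obtain this without the announced result.
\end{abstract}
\maketitle
\tableofcontents

\section{Notation and Conventions}

We fix embeddings of $\overline\Q$ in $\mathbb{C}$ and in $\overline\Q_2$, and write $\tau$ for complex conjugation. Frobenius elements $\Frob_v$ are arithmetic. Let $W=W(\overline\F_2)$, with Frobenius automorphism $\sigma$. The character of $\Q(\sqrt d)$ is $\varepsilon_d$. An imaginary quadratic field $K$ has discriminant $D_K$, character $\varepsilon_K$ and ring class fields $K[c]$. The symbol $\sim$ means equality up to a unit.

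Let $g=\sum a_nq^n\in S_{2k}(\Gamma_0(N_g))$ be a normalized newform. We write $\OO$ for the ring of integers of a finite extension of $\Q_2$ containing the $a_n$, and $\pi$ for a uniformizer. Let $V=V_g$ be the self-dual twist of the $2$-adic representation of $g$, so that $V=V_2E$ if $g$ belongs to an elliptic curve $E$. A stable lattice $T\subset V$ has a perfect alternating pairing $\langle\,,\rangle:T\times T\to\OO(1)$. Put
$$P_\ell(X)=1-a_\ell\ell^{-k}X+\mathbf 1_{\ell\nmid N_g}\,\ell^{-1}X^2 .$$
For odd $\ell$ this equals $\det(1-X\Frob_\ell^{-1}\mid V^{I_\ell})$. Bloch--Kato Selmer groups are denoted by $H^1_{\mathrm f}$.

\section{Introduction}

When the $L$-function of a newform $f$ of weight $2k$ has root number $-1$, the Beilinson--Bloch conjecture predicts a null-homologous cycle of infinite order on the motive of $f$. Heegner cycles are the natural candidates. In weight $2$, the Gross--Zagier formula and the Mordell--Weil theorem convert $L'(f,1)\ne0$ into the non-vanishing of a Selmer class. In higher weight it is not known that a cycle of non-zero height has a non-zero $p$-adic Abel--Jacobi image, so analytic non-vanishing theorems say nothing about these images.

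Kriz \cite{Kr} detected Abel--Jacobi images by congruences. If $f$ is Eisenstein modulo $p$, he compared the $p$-adic $L$-function of Bertolini--Darmon--Prasanna \cite{BDP1} with that of Katz. This gave non-trivial cycles in examples of higher weight, and points on a positive proportion of the quadratic twists of semistable elliptic curves with a $3$-isogeny. In this paper we bring these two themes together and produce cycles of higher weight for a set of twists of density one. We take $p=2$ and replace the Eisenstein series by an elliptic curve. A congruence between $L$-values is usually of the form $0\equiv0$ in this setting. What we transport across the congruence is the \emph{ratio} of a $2$-adic $L$-function to the determinant of a Selmer complex.

\subsection{Main Results}

\begin{assumptions}\label{ass}
Let $f\in S_{2k}(\Gamma_0(N))$ be a normalized newform such that
\begin{enumerate}
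\item $k\ge2$, and $N>4$ is odd;
\item the image of the residual representation $\rb$ of $V_f$ is conjugate to $GL_2(\F_2)$.
\end{enumerate}
\end{assumptions}

For rational $f$, condition (2) says that the mod $2$ representation is surjective. If the primes dividing $2N$ split in an imaginary quadratic field $K$, let $y_K\in H^1_{\mathrm f}(K,V_f)$ be the $2$-adic Abel--Jacobi image of the trace to $K$ of the Heegner cycle of conductor $1$ \cite{Ne1}.

Call $(E,K)$ a \emph{BSD pair} for $\rb$ if $E/\Q$ is an elliptic curve with $E[2]\cong\rb$, the primes dividing $2N_E$ split in $K$, $\ord_{s=1}L(E/K,s)=1$, and the $2$-part of the Birch and Swinnerton-Dyer formula holds for $E/K$.

\begin{theorem}[Main Theorem]\label{main}
Let $f$ be as in Assumptions \ref{ass}, and let $(E,K)$ be a BSD pair for $\rb$ such that the primes dividing $N$ split in $K$. If $\dim H^1_{\mathrm f}(K,V_f)\le1$, then $y_K\neq0$.
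\end{theorem}

To descend to $\Q$ we must be able to vary $K$. Either of the following inputs suffices.
\begin{itemize}
\item[(A)] If the $2^\infty$-Selmer corank of an elliptic curve over $\Q$ is at most $1$, then it equals the analytic rank, and the $2$-part of the Birch and Swinnerton-Dyer formula holds.
\item[(B)] There is one BSD pair $(E,K_0)$ for $\rb$ with $(D_{K_0},N)=1$.
\end{itemize}
Statement (A) is the main theorem of OpenAI's preprint \cite{OA1}. We use it only as a black box, and have not checked its proof. Statement (B) can be verified for a given $\rb$ by a finite computation; see Example \ref{ex}.

\begin{theorem}\label{converse}
Let $f$ be as in Assumptions \ref{ass}, and assume \textup{(A)} or \textup{(B)}. Suppose that $f$ has root number $-1$ and that $\dim H^1_{\mathrm f}(\Q,V_f)\le1$. Then $H^1_{\mathrm f}(\Q,V_f)$ has dimension $1$ and is spanned by the Abel--Jacobi image of a Heegner cycle. This cycle has infinite order modulo algebraic equivalence.
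\end{theorem}

\begin{theorem}\label{density}
Let $f$ be as in Assumptions \ref{ass}, with Fourier coefficients in $\Q$, or more generally in $\Q_2$. Assume \textup{(A)}. Then for $100\%$ of the odd fundamental discriminants $d$ for which $f\otimes\varepsilon_d$ has root number $-1$, ordered by $|d|$, the group $H^1_{\mathrm f}(\Q,V_f\otimes\varepsilon_d)$ has dimension $1$ and is spanned by the Abel--Jacobi image of a Heegner cycle. Under \textup{(B)} in place of \textup{(A)}, the same holds among the $d$ prime to $2D_{K_0}$.
\end{theorem}

Theorem \ref{density} is the analogue for algebraic cycles of the odd half of Goldfeld's conjecture. For almost all of these twists, the cycle predicted by the root number exists and the $2$-adic Abel--Jacobi map is onto the Selmer group. We do not prove that the complex derivative $L'(f\otimes\varepsilon_d,k)$ is non-zero, and we do not bound the rank of the Chow group from above.

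\begin{remark}
Non-vanishing and converse theorems for Heegner cycles have been proved at odd primes, under various local and residual hypotheses, by Wang \cite{Wa}, Longo--Pati--Vigni \cite{LPV} and Keller--Yin \cite{KY}, among others. The last of these builds on \cite{Kr} and \cite{CGLS}. For density one statements the prime $2$ is essential, since that is where Smith's theorem \cite{Sm} applies. For elliptic curves, the $2$-converse and Goldfeld's conjecture are announced in \cite{OA2}; see also \cite{BT2}. Earlier, Kriz and Li \cite{KL} used congruences modulo $2$ to propagate the non-vanishing of Heegner points, and the $2$-part of the Birch and Swinnerton-Dyer formula, to a set of twists of density zero.
\end{remark}

\begin{remark}
The principle that a main conjecture passes across a congruence once one divisibility is known is due to Greenberg and Vatsal \cite{GV}. We apply it along characters ramified at auxiliary split primes. Such tame deformations, and the idea of making a first-order pairing non-degenerate by the choice of a Frobenius element, come from \cite{OA3}, as explained by Burungale and Tian \cite{BT1}. For Galois cohomology along an ultrafilter see also \cite{Sw}. Here we use many variables at once, and show that the first-order variation of the Selmer complex can be made generic at any height one prime, including the one of characteristic $2$. This gives the vanishing of a $\mu$-invariant, and also a divisibility of Howard's type \cite{Ho} without the use of Kolyvagin derivatives.
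\end{remark}

In Section \ref{prelim} we construct the deformations, the determinant $D$ of a Selmer complex, and a $2$-adic $L$-function $\LL$. In Section \ref{proof} we show that $D$ divides $\LL^2$, compute the quotient for elliptic curves, and prove the Main Theorem. In Section \ref{appl} we choose the auxiliary fields and prove Theorems \ref{converse} and \ref{density}.

\section{Preliminaries}\label{prelim}

In Sections \ref{prelim} and \ref{proof} we fix a surjection $\rb:G_\Q\to GL_2(\F_2)$, an imaginary quadratic field $K$, and a finite set $S\ni2$ of primes split in $K$, outside which $\rb$ is unramified. Then $D_K\equiv1\bmod 8$ and $\rb(G_K)=GL_2(\F_2)$. Let $\Sigma$ consist of one prime of $K$ above each prime of $S$, including the prime $\pp\mid2$ given by our embedding. We also write $S$ for $\Sigma\cup\overline\Sigma$.

A \emph{datum} is a pair $(g,\eta)$. Here $g$ has residual representation $\rb$ and level supported on $S$, and is either as in Assumptions \ref{ass} or the newform of an elliptic curve. The character $\eta:G_K\to\{\pm1\}$ is everywhere unramified, with $\eta(\Frob_\pp)=1$. Non-trivial $\eta$ are needed only in connection with (B).

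We will use two facts about $V=V_g$. First, some element of $G_K$ acts on $V$ by a scalar of infinite order \cite{Bo}. Second,
\begin{equation}\label{inertia}
V^{I_2}=0 .
\end{equation}
For $k\ge2$ this holds because no Hodge--Tate weight is zero. If it failed for an elliptic curve, the curve would be potentially ordinary with $V$ potentially split at $2$. It would then have complex multiplication by a field in which $2$ splits \cite[IV, A.2.4]{Se}, which is incompatible with the image of $\rb$.

\subsection{Tame deformations}

Fix a non-principal ultrafilter on the positive integers. Limits in $n$, and the words ``almost all $n$'', refer to it.

\begin{definition}\label{def}
A \emph{deformation} in $d$ variables consists, for each $n$, of distinct primes $\ell_{1,n},\dots,\ell_{d,n}\notin S$ and homomorphisms
$\chi_{i,n}:\Gal(K[\ell_{i,n}]/K)\to\Z/2^{m_i(n)}$, with $m_i(n)\to\infty$, such that:
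\begin{enumerate}
\item each $\ell_{i,n}$ splits in $K$, and $\rb(\Frob_{\ell_{i,n}})$ has order $3$;
\item for each $v\in\Sigma$, the vector $(\lim_n\chi_{i,n}(\Frob_v))_i\in\Z_2^d$ is non-zero;
\item for at least two $i$, every $\chi_{i,n}$ is surjective on an inertia group above $\ell_{i,n}$.
\end{enumerate}
\end{definition}

Put $\Lambda=\OO[[t_1,\dots,t_d]]$, with maximal ideal $\mm$, and put $c_n=\prod_i\ell_{i,n}$. The character
$$\Psi_n=\eta\prod_i(1+t_i)^{\chi_{i,n}}$$
is defined modulo any given $\mm^j$ for almost all $n$. The limit is a character $\Psi:\GG\to\Lambda^\times$ of the ultrapower $\GG$ of $G_K$, and conjugation by $\tau$ inverts it. On the decomposition group at $v\in S$ it is continuous and unramified. By (2), $\Psi(\Frob_v)$ is non-constant modulo $\pi$. By (3), $\Psi$ has infinite order modulo every height one prime of $\Lambda$.

Fix a finite set of rational primes whose prime factors in $K$ generate the class group. Let $S_n$ be its union with $S$ and the primes dividing $c_n$. Call $h=(h_n)\in\GG$ \emph{admissible} if, for some sequence $m(n)\to\infty$ and almost all $n$, the element $\rb(h_n)$ has order $3$ and $h_n$ acts trivially on
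$$K_n=K\bigl(\mu_{2^{m(n)}},(\OO_{K,S_n}^\times)^{1/2^{m(n)}}\bigr).$$
Fix $h_0\in G_K$ generating a pro-$3$ group, with $\rb(h_0)\ne1$. It is admissible, since $K_n/K$ is a $2$-extension. If $\gamma_1,\gamma_2\in\GG$ act trivially on $\mu_{2^\infty}$ and on $\rb$, then $[\gamma_1,\gamma_2]h_0$ is also admissible, since $K_n$ is abelian over $K(\mu_{2^{m(n)}})$.

\begin{construction}\label{new}
Let $h$ be admissible. Choose a prime $\fl_n$ of degree one, outside $S_n$ and prime to $D_K$, whose Frobenius agrees with $h_n$ on $K_n$, on $\rb$, and on any further finite extension prescribed in advance. The $S_n$-units are $2^{m(n)}$-th powers modulo $\fl_n$. By class field theory there is therefore a character $\psi_n:G_K\to\Z/2^{m(n)}$ which is totally ramified at $\fl_n$, unramified elsewhere, and totally split at $S_n$. Then $\psi_n-\psi_n^\tau$ is a ring class character, and we adjoin it as a new variable. A deformation obtained by finitely many such steps is an \emph{enlargement}.
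\end{construction}

Deformations exist. For an ideal $\mathfrak a$, put $u(\mathfrak a)=\alpha/\bar\alpha$, where $\alpha$ generates $\mathfrak a^{h_K}$. For $v\in\Sigma$ the element $u(v)$ is not a root of unity, so its Kummer character $G_{K(\mu_{2^\infty})}\to\Z_2(1)$ has a kernel of measure zero. Choose $h\in G_{K(\mu_{2^\infty})}$ outside these kernels, with $\rb(h)$ of order $3$. Choose primes $\fl_n$ of degree one with Frobenius $h$ on $\rb$ and on $K(\mu_{2^n},u(v)^{1/2^n}:v\in\Sigma)$. The $2^n$-th power residue symbols $\mathfrak a\mapsto(u(\mathfrak a)/\fl_n)$ satisfy (1) and (2). Two applications of Construction \ref{new} with $h_0$ give (3).

\subsection{The logarithm in the unramified tower}

Let $F_m/\Q_2$ be unramified of degree $2^m$, and let $\Gamma=\varprojlim\Gal(F_m/\Q_2)$. The Bloch--Kato logarithm, evaluated on the differential of $g$, identifies $H^1_{\mathrm f}(F_m,V)$ with $F_m\otimes_{\Z_2}\OO$.

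\begin{lemma}\label{bounds}
There is a constant $B$ such that, for all $m$,
$$2^B\OO_{F_m}\otimes\OO\subset\log H^1_{\mathrm f}(F_m,T),\qquad
P_2(\sigma)\log H^1_{\mathrm f}(F_m,T)\subset2^{-B}\OO_{F_m}\otimes\OO .$$
\end{lemma}

\begin{proof}
For an elliptic curve, $2P_2(\sigma)$ kills the points of the identity component of the special fibre of the N\'eron model, whatever the reduction type. The component groups are bounded. Both inclusions thus follow from the formal logarithm.

Let $k\ge2$ and $F=W[1/2]$. Then $V$ is crystalline, and $P_2(X)=\det(1-X\varphi)$ on $\mathbf D=D_{\mathrm{cris}}(V)$. By \eqref{inertia}, $H^1(F,T)$ is $2$-adically complete with finite torsion, and its invariants under $\sigma^{2^m}$ are $H^1(F_m,T)$. The exponential
$$\exp:(\mathbf D/\mathrm{Fil}^0)\otimes F\to H^1(F,V)$$
is a continuous map of Banach spaces. This gives the first inclusion.

Since $1-\varphi$ is surjective on $\mathbf D\otimes F$, the image of $\exp$ is $H^1_{\mathrm f}(F,V)$. This is closed, because a limit of crystalline representations of $G_F$ with bounded weights is crystalline \cite{Be}. By the open mapping theorem, $H^1_{\mathrm f}(F,T)$ lies in the image of a bounded set. The kernel of $\exp$ is the image of $(\mathbf D\otimes F)^{\varphi\otimes\sigma=1}$, which is killed by $P_2(\sigma)$. This gives the second inclusion.
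\end{proof}

Put $L=\varprojlim H^1_{\mathrm f}(F_m,T)$, inside the rank two $\OO[[\Gamma]]$-module $\varprojlim H^1(F_m,T)$. By local duality and the first inclusion, the quotient embeds in $\varprojlim\Hom(2^B\OO_{F_m},\OO)\cong\OO[[\Gamma]]$. As $L$ is also isotropic, $L[1/2]$ is a direct summand of rank one, equal to its own orthogonal complement.

Let $M=T\otimes\Lambda(\Psi)$ and $v\mid2$. By \eqref{inertia} and duality, $H^0(K_v,\cdot)$ and $H^2(K_v,\cdot)$ vanish on every fibre of $M[1/2]$. Base change of $L$ along $\Psi:\Gamma\hookrightarrow\Lambda^\times$ gives a free direct summand of rank one
$$L_v\subset H^1(K_v,M)[1/2],$$
whose fibre at $t=0$ is $H^1_{\mathrm f}(K_v,V)$.

Choose $\Omega\in W[[t_1,\dots,t_d]]^\times$ with $\sigma(\Omega)=\Psi(\Frob_\pp)^{-1}\Omega$. For $(z_m)\in L$, the sums $\sum_{\gamma}\gamma(P_2(\sigma)\log z_m)[\gamma]$ over $\Gal(F_m/\Q_2)$ are compatible, and they are bounded by the second inclusion. Applying $\Psi$ to their limit and dividing by $\Omega$ gives a $\sigma$-invariant element. We obtain a $\Lambda$-linear map
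$$\Log:L_\pp\to\Lambda[1/2].$$

\subsection{Selmer complexes}

Let $G_n$ be the Galois group of the maximal extension of $K$ unramified outside $S$ and $c_n$. By Definition \ref{def}(1), both the local and the unramified cohomology of $\rb$ vanish at the primes dividing $c_n$. Hence $H^i(G_n,\rb)=H^i(G_{K,S},\rb)$. The complex $\RG(G_n,T\otimes(\Lambda/\mm^j)(\Psi_n))$ therefore has a minimal free model whose ranks are independent of $n$ and $j$.

Take the ultraproduct over $n$ of the continuous cochain complexes, and then the inverse limit over $j$. The result is a perfect complex $\RG(M)$ of $\Lambda$-modules, whose formation commutes with passage to quotients of $\Lambda$. At $v\in S$ the same procedure gives the usual $\RG(K_v,M)$. Restriction, cup products and Poitou--Tate duality \cite[Chapters 5 and 6]{Ne2} pass to the limit. The primes dividing $c_n$ contribute nothing to the duality.

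Let $x$ be a prime of $\Lambda$, with residue field $\kappa$. A cocycle for $M/xM$ is represented by a sequence of cocycles modulo $\mm^{j(n)}$, with $j(n)\to\infty$, and so defines a function on $\GG$. If this function is the coboundary of a vector, then the same holds modulo each $\mm^j$ for almost all $n$. Thus $H^1(\RG(M)\otimes\kappa)$ embeds in the abstract group cohomology $H^1(\GG,M\otimes\kappa)$. Here and below, tensor products of complexes are derived.

We use two Selmer complexes. The first is strict at $\Sigma$ and relaxed at $\overline\Sigma$:
$$C_\Sigma=\mathrm{Cone}\Bigl(\RG(M)\to\bigoplus_{v\in\Sigma}\RG(K_v,M)\Bigr)[-1].$$
The second, $C_{\mathrm f}$, is defined over $\Lambda[1/2]$ by the local conditions
$$U_v=L_v[-1]\quad(v\mid2),\qquad U_v=\bigl[M^{I_v}[1/2]\xrightarrow{\Frob_v-1}M^{I_v}[1/2]\bigr]\quad(v\in S,\ v\nmid2).$$
Conjugation by $\tau$ carries $M$ to its Tate dual $M^*=T\otimes\Lambda(\Psi^{-1})$, and carries each set of local conditions to the orthogonal one. So each complex $C$ satisfies $C\cong C^\vee[-3]$, where $\vee$ is the linear dual. As $\rb^{G_K}=0$, it follows that $C$ is locally represented by a square matrix in degrees $1$ and $2$. We call $\dim H^1(C\otimes\kappa)$ its \emph{corank} at $x$. The corank of $C_{\mathrm f}$ at $(t_1,\dots,t_d)$ is $\dim H^1_{\mathrm f}(K,V\otimes\eta)$.

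\begin{definition}
Let $D=D(g,\eta)\in\Lambda$ be the determinant of a square matrix representing $C_\Sigma$. It is defined up to a unit.
\end{definition}

By base change, $D\bmod\pi$ does not depend on the datum. The determinant attached to an enlargement becomes $D$ when the new variables are set to zero.

\subsection{Heegner classes and the $2$-adic $L$-function}

For $c$ prime to $S$ and $D_K$, let $x_c$ be the Heegner point of conductor $c$ whose level structure is the kernel of an ideal supported on $\Sigma$. It is an ordinary point defined over $W$. If $N_g$ is even, its level structure at $2$ is the canonical subgroup. Let $z_c\in H^1_{\mathrm f}(K[c],T)$ be the class of the Heegner cycle at $x_c$ divided by the odd number $c^{k-1}$, or the Kummer class of the Heegner point if $k=1$. To make $z_c$ integral we multiply by a fixed integer, which clears the denominators of the projectors and is independent of $c$.

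The series $\theta^{-k}g^{[2]}=\sum_{2\nmid n}a_nn^{-k}q^n$ is a $2$-adic modular function with coefficients in $\OO$. The formula of Bertolini--Darmon--Prasanna says that there is a constant $\lambda\ne0$ such that
\begin{equation}\label{bdp}
P_2(\sigma)\log_\pp(\gamma z_c)=\lambda\cdot(\theta^{-k}g^{[2]})(\gamma x_c)\qquad\text{for all $c$ and all }\gamma\in\Gal(K[c]/K).
\end{equation}
For odd level this is the case $j=k-1$ of \cite[\S\S3.7--3.8]{BDP1}; see \cite[Proposition 4.1.1]{BDP2} for the passage to classical Heegner cycles. For elliptic curves of arbitrary reduction type, see \cite{KL} and \cite[\S4.5]{BT1}.

\begin{proposition}\label{analytic}
There are elements $\LL=\LL(g,\eta)\in\Lambda$ and $y\in H^1(C_{\mathrm f})$ with the following properties.
\begin{enumerate}
\item $\LL\bmod\pi$ does not depend on the datum.
\item The element $\LL$ attached to an enlargement becomes a unit multiple of $\LL$ when the new variables are set to zero.
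\item Up to a non-zero constant, $\LL=\EE\cdot\Log(\loc_\pp y)$, where
$\EE=\prod_{v\in\Sigma,\,v\mid\ell\ne2}P_\ell(\Psi(\Frob_v)^{-1})$.
\item The value of $y$ at $t=0$ is a multiple of $y_{K,\eta}=\sum_{\gamma\in\Gal(K[1]/K)}\eta(\gamma)\gamma z_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G=\sum a_nn^{-k}q^n$, summed over the $n$ prime to $S$. Then $G=\prod_{\ell\in S,\,\ell\ne2}P_\ell(V_\ell)\,\theta^{-k}g^{[2]}$, where $V_\ell$ is $q\mapsto q^\ell$. Put
$$\LL_n=\sum_{\gamma\in\Gal(K[c_n]/K)}G(\gamma x_{c_n})\Psi_n(\gamma),\qquad y_n=\mathrm{cores}_{K[c_n]/K}(z_{c_n}\otimes1).$$
We have $\sigma(\LL_n)=\Psi_n(\Frob_\pp)^{-1}\LL_n$. So $\Omega^{-1}\LL_n$ lies in $\Lambda/\mm^j$ for almost all $n$, and we let $\LL$ be the limit. Let $y$ be the limit of the $y_n$. It lies in $L_v$ for $v\mid 2$, by the definition of $L$. For the other $v\in S$ we have $H^1(I_v,M[1/2])^{\Frob_v}=0$, since $\Psi(\Frob_v)$ is non-constant. Thus $y\in H^1(C_{\mathrm f})$.

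Modulo $\pi$, the $q$-expansion of $G$ depends only on $\rb$, and $\eta$ is trivial. As in \cite{Kr}, the $q$-expansion principle now gives (1).

By the Hecke relation for Heegner points, adjoining a prime $\ell=\fl\bar\fl$ and setting its variable to zero multiplies $\LL_n$ and $y_n$ by
$$a_\ell\ell^{1-k}-\Psi_n(\Frob_\fl)-\Psi_n(\Frob_{\bar\fl}).$$
This is a unit, because an element of order $3$ in $GL_2(\F_2)$ has trace $1$. This proves (2) and (4).

Finally, for $v\in\Sigma$ above $\ell$, the operator $V_\ell$ replaces a CM curve $A$ by $A/A[v]$, which is its image under $\Frob_v$. It therefore multiplies the weighted sum by $\Psi_n(\Frob_v)^{-1}$, and (3) follows from \eqref{bdp}.
\end{proof}

\section{Proof of the Main Theorem}\label{proof}

\subsection{First-order variation}

\begin{proposition}\label{variation}
Let $x$ be a height one prime of $\Lambda$, with residue field $\kappa$. Let $C=C_\Sigma$ if $x=(\pi)$, and $C=C_{\mathrm f}$ otherwise. Let $r$ be the corank of $C$ at $x$. There is an enlargement, with ring $\Lambda'=\Lambda[[s_1,\dots,s_e]]$, whose complex over $\kappa[[s_1,\dots,s_e]]$ is represented by an $r\times r$ matrix
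$$s_1A_1+\dots+s_eA_e+(\text{terms of degree at least }2),$$
where the $A_i$ span the space of alternating matrices over $\kappa$.
\end{proposition}

\begin{proof}
Put $R=\Lambda/x$. The group $H^1(C\otimes\kappa)$ embeds in $H^1(\GG,M\otimes\kappa)$. For $C_{\mathrm f}$ this holds because $U_v\otimes\kappa\to\RG(K_v,M\otimes\kappa)$ is bijective on $H^0$ and injective on $H^1$. For $C_\Sigma$ it holds because $\Psi(\Frob_v)$ is transcendental over $\F_2$, so that $H^0(K_v,M\otimes\kappa)=0$.

Choose a basis $a_1,\dots,a_r$, represented by cocycles with values in $M\otimes R$. The conjugates $b_j=a_j^\tau$ have values in $M^*\otimes R$. By duality they form a basis of the dual of $H^2(C\otimes\kappa)$.

\medskip
\emph{Step 1: the linear term.} Let $\psi=(\psi_n)$ come from Construction \ref{new}. It vanishes on the decomposition groups at $S$. Hence $\psi\cup a_i$ is a class with compact support, and we let $B_\psi(i,j)\in\kappa$ be its Poitou--Tate pairing with $b_j$.

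The new variable $s$ does not change the local conditions. Modulo $s^2$ it adds $s(\psi-\psi^\tau)\cup{}$ to the differential on global cochains. The coefficient of $s$ is therefore $B_\psi-B_{\psi^\tau}$. Conjugating by $\tau$ turns $\psi^\tau\cup a_i\cup a_j^\tau$ into $\psi\cup a_i^\tau\cup a_j$. Since $\langle\,,\rangle$ is alternating, the cup product of two classes of degree one is symmetric. Thus $B_{\psi^\tau}$ is the transpose of $B_\psi$, and it suffices to show that the $B_\psi$ span all $r\times r$ matrices.

\medskip
\emph{Step 2: a reciprocity law.} The class $a_i\cup b_j$ has coefficients in $R(1)$. Its invariants at $S$ vanish in $\kappa$ by orthogonality, hence in $R$. Its other invariants vanish because the classes there are either unramified or locally trivial. As the $S_n$-class group is trivial, there are cochains, unramified outside $S_n$, whose limit $\phi_{ij}$ satisfies $d\phi_{ij}=a_i\cup b_j$.

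For admissible $h$, the operator $h-1$ is invertible on $M$. Put
$$\Phi_{ij}(h)=\phi_{ij}(h)-\bigl\langle(h-1)^{-1}a_i(h),\,b_j(h)\bigr\rangle .$$
Apply Construction \ref{new} to $h$, prescribing an extension through which the $n$-th terms of all these cochains, and of $\Psi$, factor. We have $\psi\cup a_i\cup b_j=-d(\psi\cup\phi_{ij})$. So $B_\psi(i,j)$ is a sum of local invariants, each comparing this global primitive with a local one.

These invariants vanish at $S_n$, where $\psi$ is zero, and at the primes where everything is unramified. At $\fl_n$ we have $a_i=d\xi$ with $\xi=(h-1)^{-1}a_i(h)$, and the local term is the invariant of $\psi\cup(\phi_{ij}-\xi\cup b_j)$. The second factor is an unramified homomorphism taking Frobenius to $\Phi_{ij}(h)$, while $\psi$ is totally ramified. Hence, after a choice of basis of $\Z_2(1)$, the matrix $B_\psi$ is a unit multiple of $\Phi(h)$.

\medskip
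\emph{Step 3: commutators.} Let $\NN\subset\GG$ be the kernel of the action on $M\otimes R$, $M^*\otimes R$ and $\Z_2(1)$. On $\NN$ the cocycles $a_i$ and $b_j$ are homomorphisms. For $\gamma_1,\gamma_2\in\NN$, the identity $d\phi_{ij}=a_i\cup b_j$ gives
\begin{equation}\label{comm}
\Phi_{ij}([\gamma_1,\gamma_2]h_0)-\Phi_{ij}(h_0)=\langle a_i(\gamma_2),b_j(\gamma_1)\rangle-\langle a_i(\gamma_1),b_j(\gamma_2)\rangle .
\end{equation}

The modules $M\otimes\kappa$ and $M^*\otimes\kappa$ are absolutely irreducible. They are not isomorphic, since their determinants differ by $\Psi^4\neq1$. Moreover some element of $\GG$ acts on each by a scalar different from $1$. If $x=(\pi)$, take the sixth power of an element on which $\Psi$ has infinite order. Otherwise take $\gamma\cdot\tau\gamma\tau$, where $\gamma\in G_K$ acts on $V$ by a scalar of infinite order.

This element is central in $\GG/\NN$, so $H^1(\GG/\NN,\cdot)$ vanishes on both modules. The $a_i$ therefore remain linearly independent on $\NN$, as do the $b_j$. The $\kappa$-span of the image of
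$$(a_1,\dots,a_r,b_1,\dots,b_r):\NN\to(M\otimes\kappa)^r\oplus(M^*\otimes\kappa)^r$$
is a $\GG$-submodule, and by Schur's lemma it is the whole space. The right side of \eqref{comm} is bilinear in the images of $\gamma_1$ and $\gamma_2$. So these matrices span all $r\times r$ matrices, and hence so do finitely many $\Phi(h)$.
\end{proof}

\begin{lemma}\label{codim}
In Proposition \ref{variation}, put $x'=(x,s_1,\dots,s_e)\subset\Lambda'$. If $r$ is even, the enlarged complex has corank $0$ at $x\Lambda'$. If $r$ is odd, it has corank at most $1$ at every height one prime contained in $x'$.
\end{lemma}

\begin{proof}
If $r$ is even, some combination of the $A_i$ is invertible, so the determinant is non-zero in $\kappa[[s_1,\dots,s_e]]$.

Let $r=2m+1$; we may assume $m\ge1$. Let $J\subset\Lambda'_{x'}$ be the ideal of $2m\times2m$ minors of an $r\times r$ matrix representing the complex. Let $Y$ be the $m\times(m+1)$ matrix with $u$ on the diagonal and $w$ on the superdiagonal. Sending the $s_i$ to suitable linear forms gives a local homomorphism $\Lambda'_{x'}\to\kappa[[u,w]]$ under which the linear term becomes
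$$\begin{pmatrix}0&Y\\-Y^t&0\end{pmatrix}.$$
The image of $J$ contains elements with leading forms $u^{2m}$ and $w^{2m}$. It thus lies in no proper principal ideal, and neither does $J$. Since $\Lambda'_{x'}$ is factorial, $J$ lies in no height one prime.
\end{proof}

\subsection{A divisibility}

The next lemma is the usual Poitou--Tate computation; compare \cite[\S3]{JSW}. We apply it over a discrete valuation ring $R$ of one of two kinds. Either $R$ is a localization of $\Lambda[1/2]$, or $g$ belongs to an elliptic curve $E$ and $R=\Lambda/(t_1,\dots,t_d)=\Z_2$. In the second case we define $C_{\mathrm f}$ by the Kummer conditions $U_v=(E^\eta(K_v)\widehat\otimes\Z_2)[-1]$, where $E^\eta/K$ is the twist of $E$ by $\eta$. In both cases $\bigoplus_{v\in\Sigma}U_v\cong Y[-1]$ for an $R$-module $Y$ of rank one.

\begin{lemma}\label{length}
Suppose that $H^1(C_{\mathrm f})=Rz$ is free of rank one, and that $\loc z\in Y$ is not torsion. Then
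$$\ord_RD=\len H^2(C_{\mathrm f})_{\mathrm{tors}}+2\len(Y/R\loc z).$$
\end{lemma}

\begin{proof}
Let $C_0$ have the strict condition at $\Sigma$ and the conditions $U_v$ at $\overline\Sigma$. Then $H^1(C_0)=0$. Comparing $C_0$ with $C_{\mathrm f}$ and with $C_\Sigma$, and using local duality and $\tau$, we get exact sequences
\begin{gather*}
0\to Y/R\loc z\to H^2(C_0)\to H^2(C_{\mathrm f})\to0,\\
\Hom(Y,R)\to H^2(C_0)\to H^2(C_\Sigma)\to\mathrm{Ext}^1(Y,R)\to0 .
\end{gather*}
The induced map from $\Hom(Y,R)$ to $H^2(C_{\mathrm f})/\mathrm{tors}=\Hom(Rz,R)$ is the transpose of $\loc$. It is injective, with cokernel of length $\len(Y/R\loc z)-\len Y_{\mathrm{tors}}$. Adding lengths gives the stated value for $\len H^2(C_\Sigma)=\ord_RD$.
\end{proof}

\begin{proposition}\label{divisibility}
For any datum and any deformation with $\LL\ne0$, we have $D\sim\pi^\mu Q^2$ for some $\mu\ge0$ and some $Q\in\Lambda$ which is prime to $\pi$ and divides $\LL$.
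\end{proposition}

\begin{proof}
Let $x\ne(\pi)$ have height one. We must show that $\ord_xD$ is even and at most $2\ord_x\LL$. Take the enlargement of Proposition \ref{variation}, and mark its objects with a prime. By Proposition \ref{analytic}, $\LL'\ne0$, so $\loc_\pp y'$ is not torsion. Hence $C'_{\mathrm f}$ has positive corank at every prime. By Lemma \ref{codim}, $r$ is odd and the corank is exactly $1$ at each height one prime $\mathfrak q\subset x'$.

Over $R=\Lambda'_{\mathfrak q}$ the complex $C'_{\mathrm f}$ is thus represented by the $1\times1$ zero matrix. Let $z$ generate its $H^1$, and let $\beta\in R$ be the coordinate of $\loc_\pp z$ in a basis of $L'_\pp$. For $v\nmid2$, the length of $H^1(U_v)$ is the order of $P_\ell(\Psi(\Frob_v)^{-1})$. Lemma \ref{length} gives
\begin{equation}\label{square}
D'\sim(\EE\beta)^2\quad\text{in }R.
\end{equation}
Since $y'\in Rz$, Proposition \ref{analytic}(3) shows that $\EE\beta$ divides $\LL'$ in $R$.

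This holds for all $\mathfrak q\subset x'$. So in the factorial ring $\Lambda'_{x'}$, the element $D'$ is a unit times the square of a divisor of $\LL'$. Setting the new variables to zero gives the same statement for $D$ and $\LL$ in $\Lambda_x$.
\end{proof}

\subsection{Elliptic curves}

Let $(g,\eta)$ be a datum with $g$ attached to an elliptic curve $E$, and take $\OO=\Z_2$. Let $P_\eta\in E^\eta(K)$ be the Heegner point, for a modular parametrization with Manin constant $c_E$. Suppose that $P_\eta$ has infinite order. By Gross--Zagier and Kolyvagin, this is equivalent to $\ord_{s=1}L(E^\eta/K,s)=1$, and it implies that $E^\eta(K)$ has rank one and $\Sh(E^\eta/K)$ is finite. Writing $c_v$ for the Tamagawa numbers of $E^\eta$, put
$$\delta(E,\eta)=\ord_2\frac{[E^\eta(K):\Z P_\eta]^2}{c_E^2\cdot\prod_{v\in\Sigma}c_v^2\cdot\#\Sh(E^\eta/K)} .$$
By \cite[Theorem I.6.3 and \S V.2]{GZ}, this is the valuation of the ratio of the analytic order of $\Sh(E^\eta/K)$ to its true order. The computation there is unchanged for $\eta\neq1$, since an unramified twist does not change the period.

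\begin{proposition}\label{elliptic}
If $P_\eta$ has infinite order, there is a deformation for which $D\not\equiv0\bmod2$. For it, $\LL^2/D$ lies in $\Lambda$, and its constant term has valuation $\delta(E,\eta)$. In particular $\delta(E,\eta)\ge0$.
\end{proposition}

\begin{proof}
Let $z$ generate $E^\eta(K)\otimes\Z_2\cong\Z_2$, and let $\log_E$ be the logarithm at $\pp$ of a N\'eron differential. For $v\in\Sigma$ above $\ell$, the reduction of $E^\eta$ has $\ell P_\ell(\eta(v))$ non-singular points. The filtration of $E^\eta(K_v)$ by the identity component and the formal group gives
$$\#(Y/\Z_2\loc z)\sim\log_E(z)\prod_{v\in\Sigma}c_vP_\ell(\eta(v)).$$
The torsion of $H^2(C_{\mathrm f})$ is dual to $\Sh(E^\eta/K)[2^\infty]$. So, for any deformation, Lemma \ref{length} gives
$$D(0)\sim\#\Sh(E^\eta/K)\Bigl(\log_E(z)\prod_{v\in\Sigma}c_vP_\ell(\eta(v))\Bigr)^2 .$$
If the logarithm in \eqref{bdp} is normalized as $c_E^{-1}\log_E$, the constant $\lambda$ is $1$. The proof of Proposition \ref{analytic} then gives
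$$\LL(0)\sim c_E^{-1}\log_E(P_\eta)\prod_{v\in\Sigma}P_\ell(\eta(v))\ne0 .$$
Thus $\LL(0)^2/D(0)$ has valuation $\delta(E,\eta)$.

By Proposition \ref{divisibility}, it remains to find a deformation with $\mu=0$. Since $\#\Sh(E^\eta/K)$ is a square and $D(0)\sim2^\mu Q(0)^2$, the integer $\mu$ is always even. By Lemma \ref{codim} with $x=(2)$, we may choose the deformation so that $C_\Sigma$ has corank at most $1$ at $(2)$. Then $H^2(C_\Sigma)_{(2)}$ is cyclic of length $\mu$.

The duality $C_\Sigma\cong C_\Sigma^\vee[-3]$ gives this module a non-degenerate $\Lambda$-bilinear pairing with values in $\mathrm{Frac}(\Lambda)/\Lambda_{(2)}$. It is the generalized Cassels--Tate pairing of $M$ with $M^*$, composed with $\tau$ in one variable. The Cassels--Tate pairing is compatible with $\tau$, and it changes sign when $M$ and $M^*$ are exchanged because $\langle\,,\rangle$ is alternating \cite[Chapter 10]{Ne2}. The cochain homotopies proving this exist for each $n$, and so pass to the limit. Our pairing is therefore skew-symmetric. A cyclic module with a non-degenerate skew-symmetric pairing is killed by $2$. Hence $\mu\le1$, and so $\mu=0$.
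\end{proof}

\subsection{Proof of the Main Theorem}

Theorem \ref{main} is the case $\eta_0=\eta=1$ and $g=f$ of the following statement, with $S$ the set of primes dividing $2NN_E$.

\begin{theorem}\label{transfer}
Suppose that some elliptic datum $(E,\eta_0)$ has $P_{\eta_0}$ of infinite order and $\delta(E,\eta_0)=0$. Take the deformation given by Proposition \ref{elliptic}. Then for every datum $(g,\eta)$:
\begin{enumerate}
\item $\LL(g,\eta)^2\sim D(g,\eta)$ in $\Lambda$;
\item if $\dim H^1_{\mathrm f}(K,V_g\otimes\eta)\le1$, then $y_{K,\eta}\ne0$;
\item if in \textup{(2)} the form $g$ belongs to an elliptic curve $E'$, then $\delta(E',\eta)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{elliptic}, $\LL(E,\eta_0)^2\sim D(E,\eta_0)$, and both sides are non-zero modulo $2$. Now let $\LL$ and $D$ belong to $(g,\eta)$. Their reductions do not depend on the datum, so $\LL^2$ and $D$ generate the same non-zero ideal of $\Lambda/\pi$. By Proposition \ref{divisibility}, $\LL^2/D$ lies in $\Lambda$. It is a unit modulo $\pi$, and hence a unit. This proves (1).

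For (2), let $R$ be the localization of $\Lambda$ at $(t_1,\dots,t_d)$. The complex $C_{\mathrm f}\otimes R$ has corank at most $1$ at the closed point, and its $H^1$ contains the non-torsion class $y$. It is therefore represented by the $1\times1$ zero matrix. Let $z$ generate its $H^1$, and write $y=wz$. Let $\beta$ be the coordinate of $\loc_\pp z$ in a basis of $L_\pp$.

The computation \eqref{square} applies at every height one prime of $R$, so $D\sim(\EE\beta)^2$ in $R$. On the other hand $\LL\in w\EE\beta R$ by Proposition \ref{analytic}(3). By (1), $w$ is a unit of $R$. As $z$ is non-zero at $t=0$, so is $y$, and $y_{K,\eta}\ne0$ by Proposition \ref{analytic}(4).

Finally, the computation of constant terms in Proposition \ref{elliptic} is valid for any deformation. So (3) follows from (1).
\end{proof}

\section{Concrete Applications of the Main Theorem}\label{appl}

Fix an elliptic curve $E/\Q$ with $E[2]\cong\rb$. One exists: take $y^2=p(x)$, where $p$ is a cubic whose splitting field is cut out by $\rb$. Let $\DD$ be the set of squarefree integers which are squares in $\Z_\ell^\times$ for all $\ell\mid2N_E$. For $d\in\DD$, the root number of the twist $E^d$ is $\mathrm{sgn}(d)$ times that of $E$. Call $d\in\DD$ \emph{small} if the $2^\infty$-Selmer corank of $E^d$ is at most $1$. The parity of this corank is given by the root number \cite{Mo}, and equals the parity of $\dim\Sel_2(E^d)$.

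\subsection{Twists with small Selmer groups}

The following lemma is proved by the method of Mazur and Rubin \cite{MR}.

\begin{lemma}\label{twists}
Let $d_1,d_2,d_3\in\DD$ be not all of the same sign, and let $b\in\DD$ be negative. Put $m=8N_E|bd_1d_2d_3|$. Let $u>0$ be prime to $m$ and a square modulo $8N_E|b|$. Then there is a positive $s\in\DD$ with $s\equiv u\bmod m$, all of whose prime factors split in $\Q(\sqrt b)$, such that $sd_1$, $sd_2$ and $sd_3$ are small.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of primes $q\nmid m$ which split in $\Q(\sqrt b)$ and for which $\rb(\Frob_q)$ has order $2$. Their classes modulo $m$ fill a coset of the common kernel of $\varepsilon_b$ and $\varepsilon_{\Delta_E}$, and this kernel contains $u$. So any odd number of primes of $\mathcal P$ can be completed, by one more in a suitable class, to a set whose product is $u$ modulo $m$.

For $q\in\mathcal P$, the group $H^1(\Q_q,\rb)$ is a hyperbolic plane for its Tate quadratic form. One isotropic line is the unramified one. The other is the Kummer image of every ramified twist \cite{KMR1}. For finite $Z\subset\mathcal P$, define $\Sel_i(Z)\subset H^1(\Q,\rb)$ by the following conditions: the Kummer condition of $E^{ud_i}$ at the places dividing $m\infty$, the ramified isotropic line at $Z$, and the unramified condition elsewhere. If $s=\prod_{q\in Z}q\equiv u\bmod m$, then $\Sel_i(Z)=\Sel_2(E^{sd_i})$.

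Adding $q$ to $Z$ lowers $\dim\Sel_i(Z)$ by $1$ if $\Sel_i(Z)$ has non-zero localization at $q$, and raises it by $1$ otherwise \cite[\S7]{KMR2}. The differences of the three dimensions modulo $2$ are therefore independent of $Z$. By the hypothesis on signs, the three dimensions never all have the same parity.

Let $H$ be the sum of the three groups $\Sel_i(Z)$. An $\F_2$-vector space is a union of at most three proper subspaces only if there are three, each of index $2$. As the three dimensions are not all $1$, some linear form on $H$ is non-zero on each non-zero $\Sel_i(Z)$.

Put $F=\Q(E[2],\mu_m)$. The group $\Gal(F/\Q)$ has a normal subgroup of order $3$ without fixed vectors in $\rb$, so $H^1(\Gal(F/\Q),\rb)=0$. As $\rb$ is absolutely irreducible, evaluation $G_F\to\Hom(H,\rb)$ is surjective. By the Chebotarev theorem, our linear form is the localization $\xi\mapsto\xi(\Frob_q)\bmod(\Frob_q-1)$ at some $q\in\mathcal P$, which can be taken in any of the classes modulo $m$ described above.

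Adding this $q$ lowers every positive dimension and raises the others to $1$. After finitely many steps all three dimensions are at most $1$, and they remain so. We stop after an even number of steps, choosing the last class so that $s\equiv u\bmod m$.
\end{proof}

\subsection{Changing the imaginary quadratic field}

Call $K$ \emph{good} if the hypothesis of Theorem \ref{transfer} holds over $K$ for some $S$. It then holds for every larger set of split primes. Under (A), every $K=\Q(\sqrt b)$ with $b\in\DD$ negative is good. Indeed, Lemma \ref{twists} gives $s$ with $s$ and $sb$ small, and then $(E^s,K)$ is a BSD pair. Here and below we use the invariance of the Birch and Swinnerton-Dyer quotient under isogeny and restriction of scalars \cite{Mi}.

Without (A), one BSD pair produces enough good fields.

\begin{proposition}\label{fields}
Let $(E,K_0)$ be a BSD pair, and put $d_0=D_{K_0}$. Then $\Q(\sqrt{ad_0})$ is good for every positive $a\in\DD$ prime to $d_0$.
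\end{proposition}

\begin{proof}
For small $d$, let $\delta(d)$ be the $2$-adic valuation of the ratio of the analytic order of $\Sh(E^d/\Q)$ to its true order if $E^d$ has analytic rank at most $1$, and let $\delta(d)=+\infty$ otherwise.

Let $a>0>b$ be coprime elements of $\DD$. Let $s\in\DD$ be a positive product of primes split in $K=\Q(\sqrt{ab})$, and suppose that $as$ and $bs$ are small. Apply Proposition \ref{elliptic} and Theorem \ref{transfer} to the curve $E^s$ and the genus character $\varepsilon_a|_{G_K}$. We obtain
\begin{equation}\label{ineq}
\delta(as)+\delta(bs)\ge0,\quad\text{with equality if and only if $\Q(\sqrt{ab})$ is good.}
\end{equation}
Put $\alpha=\delta(1)$. By hypothesis $\alpha$ is finite and $\delta(d_0)=-\alpha$.

\emph{Step 1.} Suppose that $b<0$ is small with $\delta(b)=-\alpha$. Let $s>0$ be a product of primes split in $\Q(\sqrt b)$, with $s$ and $sb$ small. By \eqref{ineq}, the field $\Q(\sqrt b)$ is good, and hence $\delta(s)+\delta(sb)=0$. Applied to the pairs $(s,b)$ and $(1,sb)$, \eqref{ineq} also gives $\delta(s)\ge\alpha$ and $\delta(sb)\ge-\alpha$. So $\delta(s)=\alpha$ and $\delta(sb)=-\alpha$.

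\emph{Step 2.} Let $a>0$ be small and prime to $d_0$. By Lemma \ref{twists}, there is a product $s$ of primes split in $K_0$ such that $s$, $sd_0$ and $sad_0$ are small and every prime factor of $a$ splits in $\Q(\sqrt{sd_0})$. Step 1 for $(d_0,s)$ gives $\delta(sd_0)=-\alpha$. Step 1 for $(sd_0,a)$ then gives $\delta(a)=\alpha$.

\emph{Step 3.} Let $a$ be as in the statement. By Lemma \ref{twists}, there is a product $s$ of primes split in $\Q(\sqrt{ad_0})$ such that $s$, $sa$ and $sd_0$ are small. By Step 2, $\delta(s)=\delta(sa)=\alpha$. Since $\delta(s)+\delta(d_0)=0$, the field $\Q(\sqrt{sd_0})$ is good, and so $\delta(sd_0)=-\delta(1)=-\alpha$. Thus $\delta(sa)+\delta(sd_0)=0$, and $\Q(\sqrt{ad_0})$ is good by \eqref{ineq}.
\end{proof}

\subsection{Application to algebraic cycles}

\begin{proof}[Proof of Theorem \ref{converse}]
Under (B), take $E$ to be the curve of the given pair. If the primes dividing $2NN_E$ split in an imaginary quadratic field $K$, then $f\otimes\varepsilon_K$ has root number $+1$. By Friedberg--Hoffstein \cite[Theorem B]{FH}, non-vanishing quadratic twists exist with any finitely many local conditions compatible with root number $+1$. So there is such a $K$ with $L(f\otimes\varepsilon_K,k)\ne0$, and under (B) we may require that $D_{K_0}\mid D_K$. In either case $K$ is good.

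By Kato \cite[Theorem 14.2]{Ka}, which applies at every prime, the non-vanishing of this central value gives $H^1_{\mathrm f}(\Q,V_f\otimes\varepsilon_K)=0$. Hence $H^1_{\mathrm f}(K,V_f)=H^1_{\mathrm f}(\Q,V_f)$ has dimension at most $1$. By Theorem \ref{transfer}, $y_K\ne0$, so $y_K$ spans it.

Suppose a multiple of the cycle were algebraically trivial. Over some number field $F$, its Abel--Jacobi image would then come from a $G_F$-map $V_2J\to V_f$, with $J$ a Jacobian. Such a map is zero, because the Hodge--Tate weights $\{0,1\}$ and $\{1-k,k\}$ are disjoint. Restriction to $F$ is injective on $H^1(K,V_f)$, so this contradicts $y_K\neq0$.
\end{proof}

\subsection{Cycles in density one families of quadratic twists}

\begin{proof}[Proof of Theorem \ref{density}]
We apply Smith's theorem \cite[Theorem 2.14]{Sm} to $A=V_f/T\cong(\Q_2/\Z_2)^2$, with the Bloch--Kato local conditions. In his alternating case, the theorem says that the successive $2^j$-Selmer ranks of the favored quadratic twists, with prescribed behaviour at $2N\infty$, are distributed like the dimensions of successive kernels of random alternating matrices over $\F_2$. In particular, the twists of Selmer corank at least $2$ have density zero.

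The hypotheses are verified as for an elliptic curve with surjective mod $2$ representation \cite[\S3.1]{Sm}.
\begin{enumerate}
\item The pairing $\langle\,,\rangle$ and the self-duality of the Bloch--Kato conditions give $A$ an alternating structure.
\item As $A[2]$ is irreducible, every twist is favored and $A$ is uncofavored.
\item The only equivariant automorphism of $A[2]$ is the identity.
\item A universal Selmer element is trivial on all procyclic subgroups. It thus comes from $H^1(GL_2(\F_2),\F_2^2)$, which is zero.
\end{enumerate}
The Selmer corank of the twist by $\varepsilon_d$ is $\dim H^1_{\mathrm f}(\Q,V_f\otimes\varepsilon_d)$. So this dimension is at most $1$ outside a set of $d$ of density zero.

The odd $d$ with root number $-1$ have positive density, as do those among them which are prime to $D_{K_0}$. For odd $d$, the newform attached to $f\otimes\varepsilon_d$ has odd level and residual representation $\rb$. Its level exceeds $4$, since otherwise $\rb$ would give a cubic field of discriminant dividing $24$, and there is none. Under (B), its level is prime to $D_{K_0}$ whenever $d$ is. Theorem \ref{converse} now applies to it.
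\end{proof}

\begin{example}\label{ex}
Let $E=X_0(11)$ and $K_0=\Q(\sqrt{-7})$, in which $2$ and $11$ split. The curves $E$ and $E^{-7}$ have conductors $11$ and $539$, and analytic ranks $0$ and $1$. The $2$-part of the Birch and Swinnerton-Dyer formula holds for both \cite{Mil}. So $(E,K_0)$ is a BSD pair, and (B) holds for every $f$ of level prime to $14$ with $\rb\cong E[2]$.

There are such $f$ of level $11$ in every even weight at least $6$. To see this, multiply the newform of $E$ by Eisenstein series of level one congruent to $1$ modulo $2$, and apply the Deligne--Serre lemma. Theorem \ref{converse} holds unconditionally for these forms and for all their twists by discriminants prime to $14$.

The field $\Q(E[2])$ is the ray class field of conductor $2$ of $\Q(\sqrt{-11})$. Let $\xi$ be the Hecke character of $\Q(\sqrt{-11})$ belonging to a CM elliptic curve of conductor $121$. The theta series of $\xi^{2k-1}$ is a newform of weight $2k$ and level $121$ with rational coefficients. If $3\nmid2k-1$, then $\xi^{2k-1}\bmod 2$ is a cubic character of conductor $2$, so the residual representation of this newform is $E[2]$. For every $k\ge2$ with $k\not\equiv2\bmod3$, Theorem \ref{density} therefore gives, unconditionally, a Heegner cycle spanning the Selmer group for $100\%$ of its twists with root number $-1$ and discriminant prime to $14$.
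\end{example}

\end{document}
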